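# The sharp waist inequality for Hausdorff measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every continuous map from the unit sphere $S^n$ to $\mathbb R^k$, $k<n$, has a fiber whose $(n-k)$-dimensional Hausdorff measure is at least that of the equator $S^{n-k}$. This answers a question going back to Gromov. The target may be any metrizable space of dimension at most $k$, for example a $k$-dimensional polyhedron. We also prove the corresponding sharp inequalities for the Gaussian measure, the cube and the ball.

## 1. Introduction

Hausdorff measure $\mathcal H^d$ is normalized to agree with Lebesgue measure on $\mathbb R^d$. We write $\sigma_d=\mathcal H^d(S^d)$, and $\alpha_d$ for the volume of the unit $d$-ball. The symbol $\dim$ means covering dimension.

A Borel set is *$d$-rectifiable* if, up to an $\mathcal H^d$-null set, it lies in countably many $d$-dimensional $C^1$ submanifolds, or equivalently in countably many Lipschitz images of $\mathbb R^d$. It is *$\mathcal H^d$-σ-finite* if it is a countable union of Borel sets of finite $\mathcal H^d$ measure.

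### 1.1 The problem and earlier results

Let $f:S^n\to\mathbb R^k$ and $d=n-k\ge1$. The waist inequality says that some fiber of $f$ is at least as large as $S^d$. The following forms of it are known.

* For smooth maps in general position, Almgren's min-max theory [3] gives a fiber of volume at least $\sigma_d$. See [11, 13].
* For all continuous maps, Gromov [11] obtained a fiber with $\mathcal H^d\ge\varepsilon_{n,k}\,\sigma_d$, for some constant $\varepsilon_{n,k}>0$.
* For all continuous maps, Gromov [12] (see also Memarian [21]) proved a sharp bound for the volumes of neighborhoods of a fiber, and hence for its lower Minkowski content. Karasev and Volovikov [17] extended this to manifold targets. Klartag [18] proved the sharp Minkowski bound for the cube, and Akopyan and Karasev [2] proved it for the ball.

A lower bound on Minkowski content gives no lower bound on Hausdorff measure: a countable compact set can have infinite Minkowski content. **The problem is whether one can take $\varepsilon_{n,k}=1$.** It is stated as open in the introduction of Akopyan, Hubard and Karasev [1]. They prove it for odd maps, and the case $k=1$ follows from the isoperimetric inequality.

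Less is known for singular targets. For maps from $S^n$ to an $(n-1)$-dimensional polyhedron, the authors of [1] obtain a fiber of length at least $\pi$ and expect the true bound to be $2\pi$. The recent waist inequality of Huo, Ouyang, Shi and Tsukamoto [16] allows simplicial complexes as targets. It estimates covering numbers, with non-optimal exponent and constant.

### 1.2 Results

In Theorems 1 and 2, let $1\le k<n$ and $d=n-k$, and let $Y$ be a metrizable space with $\dim Y\le k$.

**Theorem 1.** *Every continuous map $f:S^n\to Y$ has a fiber $Z=f^{-1}(y)$ with*
$$\mathcal H^d(Z)\ge\sigma_d .$$
*More precisely, some fiber either is not $\mathcal H^d$-σ-finite or contains a $d$-rectifiable set of measure at least $\sigma_d$.*

The case $Y=\mathbb R^k$ solves the problem above. The case $d=1$ gives the bound $2\pi$ expected in [1].

**Theorem 2.**

(a) *Every continuous map $\mathbb R^n\to Y$ has a fiber $Z$ with $\int_Z e^{-\pi|x|^2}\,d\mathcal H^d\ge1$.*

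(b) *Every continuous map $(0,1)^n\to Y$ has a fiber $Z$ with $\mathcal H^d(Z)\ge1$.*

(c) *Every continuous map from the closed unit $n$-ball to $Y$ has a fiber $Z$ with $\mathcal H^d(Z)\ge\alpha_d$.*

Coordinate projections to $\mathbb R^k$ show that all these constants are sharp.

Both theorems follow from a statement about families of closed sets. Throughout, cohomology is Čech cohomology with integer coefficients. Let $Y$ be compact Hausdorff, let $\Gamma\subset Y\times\mathbb R^n$ be closed, and put $\Gamma_y=\{x:(y,x)\in\Gamma\}$. The projection $p:\Gamma\to\mathbb R^n$ is proper. We can therefore pull back the orientation class $\xi\in H^n_c(\mathbb R^n)$ and obtain the *first obstruction*
$$\phi_\Gamma=p^*\xi\in H^n_c(\Gamma).$$

**Theorem 3.** *Let $1\le d<n$, let $Y$ be compact Hausdorff with $\dim Y\le n-d$, and let $\Gamma\subset Y\times\mathbb R^n$ be closed with $\phi_\Gamma\ne0$. Then some $\Gamma_y$ either is not $\mathcal H^d$-σ-finite or contains a $d$-rectifiable set $R$ with*
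$$\int_R e^{-\pi|x|^2}\,d\mathcal H^d\ge1 .$$

### 1.3 Method and credits

Franek and Krčál [9] study zero sets of arbitrary continuous maps through the pullback of the orientation class. By working in Čech theory, they pass from nested compact neighborhoods to a closed set of any degree of wildness, so no transversality is needed. Here a similar class replaces the regular sweepouts of min-max theory, and the same passage to the limit appears in Lemma 4.

To turn the obstruction into a sharp measure estimate we take three steps.

1. If every $\Gamma_y$ admits a *barrier*, a certain supersolution of a degenerate heat equation, then $\phi_\Gamma=0$ (Section 2). Barriers form a convex set, so they can be glued over $Y$. Their Morse indices are bounded as in Andreotti–Frankel [5] and in the theory of $p$-convexity [14].
2. A closed set without a barrier carries the final distribution of a "$d$-dimensional diffusion" (Section 3). This is a Hahn–Banach argument of the kind used for polynomial hulls [7]. The differential operator is the one in Soner and Touzi's stochastic representation of mean curvature flow [23]. Klartag [19] used a martingale confined to a complex-analytic set to prove a related Gaussian estimate.
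3. On a σ-finite set, this distribution is rectifiable and has density at most $e^{-\pi|x|^2}$ (Section 4). Huisken's kernel [15] gives the density bound. The error term in his monotonicity formula controls the square function in the rectifiability criterion of Azzam and Tolsa [6].

## 2. Barriers kill the obstruction

In Sections 2–4 we fix integers $1\le d<n$.

Let $\hat{\mathbb R}^n=\mathbb R^n\cup\{\infty\}$, regarded as a smooth sphere. Let $G$ be the compact space of orthogonal projections of $\mathbb R^n$ of rank $d$, and write $P^\perp=\mathrm{Id}-P$ for $P\in G$. Let $\mathcal U$ be the vector space of functions
$$u(x,t)=\psi(x,t)+c(t),\qquad \psi\in C_c^\infty(\mathbb R^n\times\mathbb R),\quad c\in C^\infty(\mathbb R).$$
These are smooth functions on $\hat{\mathbb R}^n\times\mathbb R$. With $\nabla^2$ denoting the Hessian in $x$, put
$$Lu(x,t,P)=\partial_tu(x,t)-\frac1{4\pi}\operatorname{tr}\big(P\,\nabla^2u(x,t)\big).$$
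This function is continuous on $\hat{\mathbb R}^n\times\mathbb R\times G$, with value $c'(t)$ at $x=\infty$.

**Definition.** A *barrier* for a closed set $Z\subset\mathbb R^n$ is a function $u\in\mathcal U$ such that:

* **(B1)** $Lu>0$ on $\hat{\mathbb R}^n\times\mathbb R\times G$, and $c(t)\to\pm\infty$ as $t\to\pm\infty$;
* **(B2)** $u(0,1)<0$;
* **(B3)** $u(x,0)>0$ for all $x\in Z\cup\{\infty\}$.

A convex combination of barriers for $Z$ is again a barrier for $Z$.

We use three standard facts. In the first two, $X$ is compact Hausdorff and its subsets $A,A_i$ are closed.

* **(C1)** $H^q(X,A)=H^q_c(X\setminus A)$.
* **(C2)** If $A_1\supset A_2\supset\cdots$, then $H^q(X,\bigcap_iA_i)=\varinjlim H^q(X,A_i)$.
* **(C3)** Let $N\to Y$ be a continuous map from a locally compact Hausdorff space to a compact Hausdorff space with $\dim Y\le k$. If every fiber $N_y$ has $H_c^q(N_y)=0$ for $q>d$, then $H^q_c(N)=0$ for $q>k+d$.

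Fact (C3) follows from the Leray spectral sequence with compact supports. Its term $E_2^{a,b}$ is the degree-$a$ cohomology of $Y$ with coefficients in a sheaf whose stalks are $H^b_c(N_y)$. This vanishes for $b>d$ by hypothesis, and for $a>k$ because all sheaf cohomology of $Y$ vanishes above $\dim Y$. See [10, II.4.17 and II.5.12].

**Lemma 4.** *Let $u\in\mathcal U$ satisfy (B1). Choose $T>1$ such that $u\le-1$ for $t\le-T$ and $u\ge1$ for $t\ge T$. Put $M=\hat{\mathbb R}^n\times[-T,T]$ and $W=M\cap\{u\ge0\}$. Then $H^q(M,W)=0$ for $q>d$.*

*Proof.* The function $h=-u$ is smooth and proper on the $(n+1)$-manifold $\tilde M=\hat{\mathbb R}^n\times\mathbb R$. Outside the support of $\psi$ we have $\partial_tu=c'(t)>0$. So the critical set of $h$ is a compact subset of $\mathbb R^n\times\mathbb R$.

At a critical point $\partial_tu=0$, and (B1) gives $\operatorname{tr}(P\nabla^2h)>0$ for every $P\in G$. Thus the sum of the $d$ smallest eigenvalues of $\nabla^2h$ is positive. In particular, $\nabla^2h$ has at least $n-d+1$ positive eigenvalues there.

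Let $\varepsilon\in(0,1)$ be a regular value of $h$. Choose a bounded open neighborhood $U\subset\mathbb R^n\times\mathbb R$ of the critical set such that, on $\overline U$, we have $h\neq\varepsilon$ and $\nabla^2h$ has at least $n-d+1$ positive eigenvalues. A sufficiently $C^2$-small generic perturbation supported in $U$ turns $h$ into a Morse function and does not change the set $\{h\le\varepsilon\}$. Its finitely many critical points lie in $U$, so they have index at most $(n+1)-(n-d+1)=d$.

By Morse theory [22, §3], $\tilde M$ is obtained up to homotopy from $\{h\le\varepsilon\}$ by attaching cells of dimension at most $d$. Truncating $t$ to $[-T,T]$ gives a deformation retraction of the pair $(\tilde M,\{h\le\varepsilon\})$ onto $(M,W_\varepsilon)$, where $W_\varepsilon=M\cap\{u\ge-\varepsilon\}$. Both $M$ and $W_\varepsilon$ are compact manifolds with boundary, so Čech and singular cohomology agree for this pair. Hence $H^q(M,W_\varepsilon)=0$ for $q>d$.

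By Sard's theorem there are regular values $\varepsilon_i\downarrow0$. Since $W=\bigcap_iW_{\varepsilon_i}$, the lemma follows from (C2). ∎

**Proposition 5.** *Let $Y$ be compact Hausdorff with $\dim Y\le n-d$, and let $\Gamma\subset Y\times\mathbb R^n$ be closed. If every $\Gamma_y$ has a barrier, then $\phi_\Gamma=0$.*

*Proof.* The set $\hat\Gamma=\Gamma\cup(Y\times\{\infty\})$ is closed in $Y\times\hat{\mathbb R}^n$ and retracts onto $Y\times\{\infty\}$. Therefore
$$H^n_c(\Gamma)=H^n(\hat\Gamma,Y\times\{\infty\})\longrightarrow H^n(\hat\Gamma)$$
is injective. It sends $\phi_\Gamma$ to $\hat p^*\hat\xi$, where $\hat p:\hat\Gamma\to\hat{\mathbb R}^n$ is the projection and $\hat\xi$ generates $H^n(\hat{\mathbb R}^n)$. We show that $\hat p^*\hat\xi=0$.

*Gluing the barriers.* Suppose $u$ satisfies (B1) and (B2). The set of $y$ for which $u$ is a barrier for $\Gamma_y$ is open, because its complement is the projection to $Y$ of the compact set $\{(y,x)\in\hat\Gamma:u(x,0)\le0\}$. By hypothesis these open sets cover $Y$. Choose a finite subcover, with barriers $u^1,\dots,u^m$, and a subordinate partition of unity $\lambda_1,\dots,\lambda_m$. Then
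$$u_y=\sum_i\lambda_i(y)\,u^i$$
is a barrier for $\Gamma_y$, and $u_y(x,t)$ is continuous in $(y,x,t)$.

Choose one $T$ as in Lemma 4 for all the $u^i$. It then works for every $u_y$. Put
$$\mathbf W=\{(y,x,t)\in Y\times M:\ u_y(x,t)\ge0\}.$$
Apply (C3) to the projection $(Y\times M)\setminus\mathbf W\to Y$. By (C1) and Lemma 4 we get $H^{n+1}(Y\times M,\mathbf W)=0$. Consequently,
$$H^n(Y\times M)\to H^n(\mathbf W)\quad\text{is surjective.}\tag{1}$$

*Extending the obstruction.* Define $\Psi:M\setminus\{(0,1)\}\to\hat{\mathbb R}^n$ by
$$\Psi(x,t)=\begin{cases}x/(1-t)&\text{if }t<1\text{ and }x\ne\infty,\\ \infty&\text{otherwise.}\end{cases}$$
This map is continuous. By (B2), the map $(y,x,t)\mapsto\Psi(x,t)$ is defined on all of $\mathbf W$. Let $\eta\in H^n(\mathbf W)$ be the pullback of $\hat\xi$ under it. By (1), $\eta$ is the restriction of a class $\tilde\eta\in H^n(Y\times M)$.

The slice $Y\times\hat{\mathbb R}^n\times\{T\}$ lies in $\mathbf W$, and $\Psi$ is constant on it. So $\tilde\eta$ vanishes on this slice. The slice is a deformation retract of $Y\times M$, so $\tilde\eta=0$ and $\eta=0$.

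By (B3), $\hat\Gamma\times\{0\}\subset\mathbf W$. Since $\Psi(x,0)=x$, the restriction of $\eta$ to this set is $\hat p^*\hat\xi$. Hence $\hat p^*\hat\xi=0$. ∎

## 3. A set without a barrier carries a diffusion

Call $u$ *admissible* if it is smooth near $\mathbb R^n\times[0,1]$ and $u,\partial_tu,\nabla u,\nabla^2u$ are bounded on $\mathbb R^n\times[0,1]$.

**Definition.** A *$d$-diffusion* consists of a probability measure $\omega$ on $\mathbb R^n$ and a measurable family $(\gamma_t)_{0<t<1}$ of probability measures on $\mathbb R^n\times G$ such that, for every admissible $u$,
$$u(0,1)=\int u(z,0)\,d\omega(z)+\int_0^1\!\!\int Lu(x,t,P)\,d\gamma_t(x,P)\,dt.\tag{2}$$

Informally, a particle starts at the origin at $t=1$. As $t$ decreases, it performs Brownian motion in a varying $d$-plane, and $\omega$ is its distribution at $t=0$. We will use only the identity (2).

**Proposition 6.** *If a closed set $Z\subset\mathbb R^n$ has no barrier, then there is a $d$-diffusion with $\omega(Z)=1$.*

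*Proof.* Let $Q$ be the disjoint union of the compact spaces
$$Q_1=\hat{\mathbb R}^n\times[0,1]\times G,\qquad Q_0=Z\cup\{\infty\}.$$
Define a linear map $\Lambda:\mathcal U\to C(Q)$ by $\Lambda u=Lu$ on $Q_1$ and $\Lambda u=u(\cdot,0)-u(0,1)$ on $Q_0$.

We claim that no $\Lambda u$ is strictly positive. Suppose that $\Lambda u>0$, with $u=\psi+c$. After adding a constant to $u$, conditions (B2) and (B3) hold. By compactness, $Lu>0$ for $t\in[-\delta,1+\delta]$, for some $\delta>0$. Choose a smooth nondecreasing function $b(t)$ that vanishes on $[0,1]$ and satisfies
$$b'(t)>1+|c'(t)|+\sup|L\psi|\qquad\text{for }t\notin[-\delta,1+\delta].$$
Then $u+b$ is a barrier for $Z$, a contradiction.

Thus the subspace $\Lambda(\mathcal U)$ misses the open convex cone of strictly positive functions. By the Hahn–Banach and Riesz theorems, some nonzero finite positive measure on $Q$ annihilates $\Lambda(\mathcal U)$. Let $\gamma$ and $\omega$ be its parts on $Q_1$ and $Q_0$. Taking $u=t$ shows that they have equal mass, which we normalize to $1$. Then
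$$u(0,1)=\int u(\cdot,0)\,d\omega+\int Lu\,d\gamma\qquad(u\in\mathcal U).\tag{3}$$
This identity involves only $0\le t\le1$. It therefore holds for every admissible function with compact support in $x$.

Let $\chi\in C_c^\infty(\mathbb R^n)$ equal $1$ near $0$, and put $\chi_j(x)=\chi(x/j)$. Take $u=(1+t)\chi_j$ in (3) and let $j\to\infty$. This gives
$$2=\omega(\{x\ne\infty\})+\gamma(\{x\ne\infty\}).$$
So neither measure charges $x=\infty$, and $\omega(Z)=1$. Applying (3) to $\chi_ju$ and using dominated convergence extends (3) to all admissible $u$.

Finally, $u=c(t)$ gives $\int c'(t)\,d\gamma=c(1)-c(0)$ for all smooth $c$. So the $t$-marginal of $\gamma$ is Lebesgue measure on $[0,1]$. Disintegrating $\gamma$ over $t$ gives (2). ∎

## 4. Rectifiability and the sharp density bound

Fix a $d$-diffusion $(\omega,\gamma_t)$. For $x\in\mathbb R^n$ and $t>0$ let
$$\Phi(x,t)=t^{-d/2}e^{-\pi|x|^2/t}.$$
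Direct differentiation gives
$$\partial_t\Phi=\Big(\frac{\pi|x|^2}{t^2}-\frac d{2t}\Big)\Phi,\qquad \frac1{4\pi}\operatorname{tr}(P\nabla^2\Phi)=\Big(\frac{\pi|Px|^2}{t^2}-\frac d{2t}\Big)\Phi .$$
Subtracting, we obtain the identity behind Huisken's monotonicity formula:
$$L\Phi(x,t,P)=\frac{\pi}{t^2}\,|P^\perp x|^2\,\Phi(x,t)\ge0.\tag{4}$$
For $w\in\mathbb R^n$ and $0<t<1$ put
$$E(w,t)=\frac{\pi}{t^2}\int|P^\perp(x-w)|^2\,\Phi(x-w,t)\,d\gamma_t(x,P).$$

**Lemma 7.** *There is a set $I\subset(0,1)$ of full measure such that, for all $t\in I$, $w\in\mathbb R^n$ and $s>0$,*
$$\int\Phi(z-w,s)\,d\omega(z)\ \le\ \int\Phi(x-w,t+s)\,d\gamma_t(x,P)\ \le\ \Phi(w,1+s).\tag{5}$$
*Moreover, for every $w\in\mathbb R^n$,*
$$\int_0^1E(w,t)\,dt\le1.\tag{6}$$

*Proof.* Fix $w$ and $s$. The function $u(x,t)=\Phi(x-w,t+s)$ is admissible, and $Lu\ge0$ by (4). Put $m(t)=\int u(x,t)\,d\gamma_t$.

Let $\zeta\ge0$ be smooth with $\int_0^1\zeta=1$, and let $c(t)=\int_0^t\zeta$. Applying (2) to $(1-c)u$ and to $cu$ gives, respectively, the two inequalities
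$$\int u(\cdot,0)\,d\omega\le\int_0^1\zeta(t)m(t)\,dt\le u(0,1).$$
Since $\zeta$ is arbitrary, (5) holds for almost every $t$. All three terms in (5) are continuous in $(w,s)$. Using a countable dense set of pairs $(w,s)$, we obtain one set $I$ that works for all pairs.

Applying (2) to $u$ itself gives $\int_0^1\!\int Lu\,d\gamma_t\,dt\le\Phi(w,1+s)\le1$. Let $s\downarrow0$. Then (4) and Fatou's lemma give (6). ∎

Let $B(w,r)$ denote the closed ball. For a finite Borel measure $\mu$ on $\mathbb R^n$ define
$$\Theta_\mu(w)=\limsup_{r\downarrow0}\frac{\mu(B(w,r))}{r^d},\qquad \beta_\mu(w,r)^2=\inf_V\frac1{r^{d+2}}\int_{B(w,r)}\operatorname{dist}(z,V)^2\,d\mu(z),$$
where $V$ ranges over affine $d$-planes.

**Theorem (Azzam–Tolsa [6, Theorem 1.1]).** *Suppose that for $\mu$-almost every $w$,*
$$0<\Theta_\mu(w)<\infty\qquad\text{and}\qquad\int_0^1\beta_\mu(w,r)^2\,\frac{dr}r<\infty .$$
*Then $\mu\ll\mathcal H^d$, and $\mu$ is concentrated on a $d$-rectifiable set.*

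**Proposition 8.** *Suppose $\omega(Z)=1$ for an $\mathcal H^d$-σ-finite Borel set $Z$. Then there is a $d$-rectifiable set $R\subset Z$ such that $\omega=\rho\,\mathcal H^d|_R$ with $\rho(w)\le e^{-\pi|w|^2}$. In particular,*
$$\int_Re^{-\pi|w|^2}\,d\mathcal H^d\ge1 .$$

*Proof.* Write $\Theta=\Theta_\omega$ and $\beta=\beta_\omega$. The letter $C$ denotes constants that depend only on $d$.

*Step 1: the upper density is positive and finite.* By (5) with $s=r^2$,
$$\frac{\omega(B(w,r))}{r^d}\le e^\pi\int\Phi(z-w,r^2)\,d\omega(z)\le e^\pi .\tag{7}$$
So $\Theta\le e^\pi$ everywhere.

If $\Theta\le\lambda$ on a Borel set $A$, with $\lambda>0$, then $\omega(A)\le C\lambda\,\mathcal H^d(A)$ [20, Theorem 6.9]. Split $Z\cap\{\Theta=0\}$ into countably many Borel sets of finite $\mathcal H^d$ measure, apply this inequality to each, and let $\lambda\downarrow0$. It follows that $\Theta>0$ at $\omega$-almost every point.

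*Step 2: a lower bound at all scales.* Fix $w\in\mathbb R^n$ and $t\in I$, and put $r=\sqrt t$. For $a>0$ let
$$J(a)=r^{-d}\int e^{-a\pi|x-w|^2/r^2}\,d\gamma_t(x,P).$$
The first inequalities of (7) and (5) give, for every $s>0$,
$$s^{-d/2}\,\omega(B(w,\sqrt s))\le e^\pi\int\Phi(x-w,t+s)\,d\gamma_t .$$
Letting $s\downarrow0$, we get $\Theta(w)\le e^\pi J(1)$.

The second inequality of (5) with $s=t$ gives $J(1/2)\le2^{d/2}$. Hölder's inequality gives $J(1)^3\le J(1/2)^2J(2)$. Therefore
$$\Theta(w)^3\le C\,J(2).\tag{8}$$

*Step 3: the square function is finite.* Keep $w,t,r$ as in Step 2. For any $(x,P)$, the distance from $z$ to the plane $x+P(\mathbb R^n)$ is $|P^\perp(x-z)|$. Hence
$$\beta(w,r)^2\le r^{-d-2}\int_{B(w,r)}|P^\perp(x-z)|^2\,d\omega(z).\tag{9}$$
For $z\in B(w,r)$ we have $|x-z|^2\le2|x-w|^2+2r^2$, and so
$$r^{-d}e^{-2\pi|x-w|^2/r^2}\le e^{2\pi}\,\Phi(x-z,t).\tag{10}$$
Multiply (9) by the left side of (10) and integrate with respect to $\gamma_t$. Using (8), (10) and the definition of $E$, we obtain
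$$\Theta(w)^3\beta(w,r)^2\le C\,t\,r^{-d}\int_{B(w,r)}E(z,t)\,d\omega(z).$$
Now integrate in $w$. By Tonelli's theorem and (7),
$$\int\Theta(w)^3\beta(w,r)^2\,d\omega(w)\le C\,t\int E(z,t)\,\frac{\omega(B(z,r))}{r^d}\,d\omega(z)\le C\,t\int E(z,t)\,d\omega(z).$$
Since $dr/r=dt/(2t)$, estimate (6) yields
$$\int\Theta(w)^3\int_0^1\beta(w,r)^2\,\frac{dr}r\,d\omega(w)\le C\int\!\!\int_0^1E(z,t)\,dt\,d\omega(z)\le C.$$
Together with Step 1, this verifies the hypotheses of the Azzam–Tolsa theorem. So $\omega=\rho\,\mathcal H^d|_R$ for a $d$-rectifiable set $R$ and a function $\rho>0$ on $R$. Since $\omega(Z)=1$, we may take $R\subset Z$.

*Step 4: the density bound.* A rectifiable measure has an approximate tangent plane almost everywhere [4, Theorem 2.83]. That is, for $\mathcal H^d$-almost every $w\in R$ there is a $d$-dimensional linear subspace $V$ such that
$$\lim_{r\downarrow0}\ r^{-d}\int g\Big(\frac{z-w}r\Big)\,d\omega(z)=\rho(w)\int_Vg\,d\mathcal H^d\qquad\text{for all }g\in C_c(\mathbb R^n).$$
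If $0\le g(x)\le e^{-\pi|x|^2}$, then by (5) the left side is at most $\Phi(w,1)=e^{-\pi|w|^2}$. Let $g$ increase to $e^{-\pi|x|^2}$, whose integral over $V$ is $1$. This gives $\rho(w)\le e^{-\pi|w|^2}$. We discard the exceptional null set from $R$. ∎

**Proof of Theorem 3.** Since $\phi_\Gamma\ne0$, Proposition 5 gives a point $y$ such that $\Gamma_y$ has no barrier. Proposition 6 gives a $d$-diffusion with $\omega(\Gamma_y)=1$. If $\Gamma_y$ is $\mathcal H^d$-σ-finite, Proposition 8 provides the set $R$. ∎

## 5. The sphere, the cube and the ball

Hausdorff measure need not be multiplicative on products of unrectifiable sets. The rectifiability in Theorem 3 lets us avoid this difficulty, through the following lemma.

**Lemma 9.** *Let $Z\subset\mathbb R^m$ be an $\mathcal H^d$-σ-finite Borel set. Then $Z\times\mathbb R$ is $\mathcal H^{d+1}$-σ-finite. Moreover, there is a $d$-rectifiable set $Z'\subset Z$ such that every $(d+1)$-rectifiable subset of $Z\times\mathbb R$ lies in $Z'\times\mathbb R$, up to an $\mathcal H^{d+1}$-null set.*

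*Proof.* If $U$ has diameter at most $\delta\in(0,1]$, then $U\times[0,1]$ is covered by at most $2/\delta$ sets of diameter at most $\sqrt2\,\delta$. Hence, for every $A\subset\mathbb R^m$,
$$\mathcal H^{d+1}(A\times[0,1])\le C_d\,\mathcal H^d(A).\tag{11}$$
This proves the first claim.

Write $Z=Z'\sqcup Z''$, where $Z'$ is $d$-rectifiable and $Z''$ meets every $d$-dimensional $C^1$ submanifold in an $\mathcal H^d$-null set. This is [20, Theorem 15.6], applied to pieces of finite measure.

Let $\Sigma\subset\mathbb R^m\times\mathbb R$ be a $(d+1)$-dimensional $C^1$ submanifold. The projection $q:\Sigma\to\mathbb R^m$ has rank at least $d$ everywhere. So $\Sigma$ is covered by countably many charts $(a,b)\in\mathbb R^d\times\mathbb R$ in which $a\mapsto q(a,b)$ is an immersion for each $b$. For each $b$, the set $\{a:q(a,b)\in Z''\}$ is then Lebesgue-null. By Fubini's theorem, $\mathcal H^{d+1}(\Sigma\cap(Z''\times\mathbb R))=0$. This proves the second claim. ∎

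By (11), a null subset of $Z'$ has null product with $\mathbb R$. When we apply the area formula on $Z'\times\mathbb R$, we may therefore treat $Z'$ as a countable disjoint union of Borel pieces of $C^1$ submanifolds. We also use that diffeomorphisms preserve σ-finiteness, rectifiability and null sets.

**Proof of Theorem 1.** Replace $Y$ by the compact set $f(S^n)$, which also has dimension at most $k$. Consider the closed set
$$\Gamma=\{(f(\theta),r\theta):\ \theta\in S^n,\ r\ge0\}\subset Y\times\mathbb R^{n+1}.$$
Its slice $\Gamma_y$ is the cone over $f^{-1}(y)$.

We first check that $\phi_\Gamma\ne0$. The projection $p$ maps $\Gamma'=\Gamma\setminus(Y\times\{0\})$ homeomorphically onto $\mathbb R^{n+1}\setminus\{0\}$. We obtain a commutative square
$$\begin{array}{ccc}
H_c^{n+1}(\mathbb R^{n+1}\setminus\{0\})&\xrightarrow{\ \cong\ }&H_c^{n+1}(\mathbb R^{n+1})\\[2pt]
\downarrow{\scriptstyle\cong}&&\downarrow{\scriptstyle p^*}\\[2pt]
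H_c^{n+1}(\Gamma')&\longrightarrow&H_c^{n+1}(\Gamma).
\end{array}$$
By the exact sequence for the closed subset $Y\times\{0\}$, the kernel of the bottom arrow is the image of $H^n(Y)$. That group is zero because $\dim Y<n$. So $p^*$ is injective and $\phi_\Gamma\ne0$.

Apply Theorem 3 with $(n+1,d+1)$ in place of $(n,d)$. Let $y$ be the resulting point and put $Z=f^{-1}(y)$. If $Z$ is not $\mathcal H^d$-σ-finite, we are done.

Otherwise, polar coordinates identify $\Gamma_y\setminus\{0\}$ with $Z\times(0,\infty)$, and Lemma 9 shows that $\Gamma_y$ is $\mathcal H^{d+1}$-σ-finite. So $\Gamma_y$ contains a $(d+1)$-rectifiable set $R$ as in Theorem 3. By Lemma 9, $R$ lies, up to a null set, in the cone over a $d$-rectifiable set $Z'\subset Z$. The area formula gives
$$1\le\int_Re^{-\pi|x|^2}\,d\mathcal H^{d+1}\le\mathcal H^d(Z')\int_0^\infty r^de^{-\pi r^2}\,dr=\frac{\mathcal H^d(Z')}{\sigma_d}.$$
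The last equality is $\int_{\mathbb R^{d+1}}e^{-\pi|x|^2}dx=1$, written in polar coordinates. ∎

**Proof of Theorem 2.** In each part, let $f$ be the given map.

(a) Embed $Y$ in its Stone–Čech compactification $\beta Y$, which has the same covering dimension [8, Theorem 7.1.17]. The graph $\Gamma=\{(f(x),x):x\in\mathbb R^n\}$ is closed in $\beta Y\times\mathbb R^n$. The projection $p:\Gamma\to\mathbb R^n$ is a homeomorphism, so $\phi_\Gamma\ne0$.

By Theorem 3, some fiber either is not σ-finite or contains a $d$-rectifiable set $R$ with $\int_Re^{-\pi|x|^2}d\mathcal H^d\ge1$. In the first case the integral over the fiber is infinite. This proves (a).

(b) We use the transport map from [18]. Define a diffeomorphism $\tau:\mathbb R^n\to(0,1)^n$ by
$$\tau(x)_i=\int_{-\infty}^{x_i}e^{-\pi v^2}\,dv .$$
The singular values of $D\tau(x)$ are the numbers $e^{-\pi x_i^2}\le1$. The Jacobian of $D\tau(x)$ on any $d$-plane is at least the product of the $d$ smallest of them, and hence at least $e^{-\pi|x|^2}$.

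Apply the proof of (a) to $f\circ\tau$. If the resulting fiber is not σ-finite, neither is its image under $\tau$. Otherwise, the corresponding fiber of $f$ contains $\tau(R)$, and the area formula gives
$$\mathcal H^d(\tau(R))\ge\int_Re^{-\pi|x|^2}\,d\mathcal H^d\ge1 .$$

(c) We use the Archimedes projection, as in [2]. Let $q$ be the projection of $S^{n+1}\subset\mathbb R^n\times\mathbb R^2$ onto the closed unit $n$-ball. Apply Theorem 1 to $f\circ q$. The resulting fiber is $q^{-1}(Z)$ for some fiber $Z$ of $f$. We may assume that $\mathcal H^d(Z)<\infty$.

For $|x|<1$ and $0<\varphi<2\pi$ put
$$F(x,\varphi)=\big(x,\ \sqrt{1-|x|^2}\cos\varphi,\ \sqrt{1-|x|^2}\sin\varphi\big).$$
This is a diffeomorphism onto an open subset of $S^{n+1}$. The part of $q^{-1}(Z)$ outside its image is $\{(x,\sqrt{1-|x|^2},0):x\in Z\}$. This set is a countable union of Lipschitz images of subsets of $Z$, so it is $\mathcal H^{d+1}$-null.

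By Lemma 9, $q^{-1}(Z)$ is $\mathcal H^{d+1}$-σ-finite. By Theorem 1 it therefore contains a $(d+1)$-rectifiable set of measure at least $\sigma_{d+1}$. By Lemma 9 again, this set lies, up to a null set, in $F(Z'\times(0,2\pi))$ for a $d$-rectifiable set $Z'\subset Z\cap\{|x|<1\}$.

For a $d$-dimensional subspace $V\subset\mathbb R^n$, let $x^V$ be the orthogonal projection of $x$ onto $V$. The Jacobian of $F$ on $V\times\mathbb R$ is
$$\sqrt{1-|x|^2}\,\sqrt{1+\frac{|x^V|^2}{1-|x|^2}}=\sqrt{1-|x|^2+|x^V|^2}\le1 .$$
Hence $\sigma_{d+1}\le2\pi\,\mathcal H^d(Z')$. Since $\sigma_{d+1}=2\pi\alpha_d$, we conclude that $\mathcal H^d(Z)\ge\alpha_d$. ∎
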